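\documentclass[11pt, a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\usepackage[all, cmtip]{xy}

\newtheorem*{MTh}{Main Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rm}{Remark}
\newtheorem{Ex}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\TAQ}{TAQ}
\DeclareMathOperator{\fib}{fib}

\begin{document}
\title{Free actions on products of spheres and filtered cochains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We put a weight filtration on the $E_\infty$-algebra of cochains of a Borel construction. It yields the rank conjecture for products of odd-dimensional spheres at all primes $p>3d$, where $d$ is the number of distinct dimensions among the factors. The number of spheres and their dimensions are arbitrary.
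\end{abstract}

\maketitle

\section{Introduction}
The rank conjecture predicts that $r\leq k$ whenever $(\Z/p)^r$ acts freely on a product $X$ of $k$ spheres. For $p=2$ it was recently proved by VandeBogert \cite{VandeBogert}. For odd $p$ and spheres of a single dimension, it is due to Carlsson \cite{Carlsson} if the action on homology is trivial and to Adem and Browder \cite{AdemBrowder} in general. With unequal dimensions, it is known for $k\leq 2$ by Heller \cite{Heller}, for $p>3\dim X$ by Hanke \cite{Hanke}, and by Okutan and Yal\c{c}\i n \cite{OkutanYalcin} when the dimensions are large in terms of their differences, of $k$ and of the group.

If cochains were strictly commutative, one could argue as in rational homotopy theory \cite{Halperin}. Each odd sphere contributes one polynomial in $r$ variables, a free action forces the common zeros of these polynomials to be isolated, and Krull's height theorem gives $r\leq k$. Modulo $p$, long products interact with Steenrod operations, as in \cite{Petrov}, and could contribute further polynomials. Hanke excludes this by taking $p$ so large that a commutative model exists in all relevant degrees.

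We work instead with $E_\infty$ cochains, as Ungheretti \cite{Ungheretti} did in completing Jones' theorem on free loop spaces. There, a comparison map that would need strict commutativity is built inductively from the natural $E_\infty$-structure, and acyclicity of the operad removes each obstruction. Our induction involves the quotients of the operad by symmetric groups, which are not acyclic. We locate their homology with the bar construction and introduce weights for which it meets no obstruction.

\begin{MTh}
Let $G=(\Z/p)^r$ and let $X$ be a finite-dimensional $G$-CW complex with the integral cohomology ring of $S^{n_1}\times\dots\times S^{n_k}$. Suppose that the $n_i$ are odd and take $d\geq1$ distinct values. If $p>3d$, then some isotropy group has rank at least $r-k$. In particular, if the action is free, then $r\leq k$.
\end{MTh}

\begin{Rm}
The bound is attained by products of linear actions, and nothing is assumed about the action on homology. The theorem is not the whole rank conjecture: even-dimensional factors and odd primes $p\leq 3d$ are not covered.
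\end{Rm}

For example, the conjecture holds for all the spaces
\[(S^m)^a\times (S^n)^b,\qquad m,n\text{ odd},\]
at every prime $p\geq7$. Since $d\leq k$, it also holds for every product of $k$ odd spheres once $p>3k$.

Several ingredients have older sources. The weights on group cochains imitate those on the cohomology of the additive group in \cite{CPSK}. The first inequality in \eqref{eq:eps} is the analogue of Lazard's condition on $p$-valuations \cite{Lazard}. Estimating cells through bar constructions is a method of \cite{GKRW}, and the final count for nontrivial actions on homology follows \cite{AdemBrowder}.

\subsection{Conventions}
Complexes are cohomologically graded, with $C[1]^i=C^{i+1}$. A complex \emph{lies in} a range of degrees if its cohomology vanishes outside that range. We fix a finite group $\Gamma$. For an $\F$-scheme $Z$, let $\DD(Z)$ be the symmetric monoidal $\infty$-category of quasi-coherent complexes on $Z$ with an $\OO_Z$-linear action of $\Gamma$. An \emph{algebra} is a commutative algebra object in the sense of \cite{Lurie}, and $\Sym$ is the free algebra functor. We say \emph{strict} for ordinary commutative differential graded algebras.

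If all derived fibres of a perfect complex lie in degrees $\geq a$, then so does the complex. On a quasi-projective variety, and after forgetting $\Gamma$, it is then represented by a complex of vector bundles starting in degree $a$.

\subsection{Filtered objects}
A filtered object is a sequence $N_0\to N_1\to\cdots$. For Day convolution, the colimit and the associated graded are symmetric monoidal and preserve colimits. We use two filtrations at once. The \emph{weight} filtration is written $N_w$, with colimit $|N|$ and quotients $\gr^W_wN$. The object $U\langle w\rangle$ equals $U$ in weights $\geq w$ and zero below. The \emph{level} filtration is written $M(l)$, with associated graded $\gr M$. Quotients always mean cofibres.

\subsection{Cochains of the Borel construction}\label{sec:borel}
Until the proof of the Main Theorem, $X$ is any space with an action of $G_0\times\Gamma$, where $G_0=(\Z/p)^s$, subject to the following. The ring $H^*(X;\F)$ is exterior on finitely many generators, whose distinct degrees $m_1<\dots<m_d$ are odd, and $p>3d$. The group $G_0$ acts trivially on $Q=I/I^2$, where $I=H^{>0}(X;\F)$. We put $E=E_0\times G_0$, where $E_0=\Z/p$ acts trivially on $X$.

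Let $D$ be the top degree of $H^*(X;\F)$ and $c=D+2$. For $0\leq\mu\leq n$, let $A_{n,\mu}\subset S^*(X;\F)$ consist of all cochains of degree $<n$ and those cocycles of degree $n$ whose class is in $I^\mu$. Let $A(l)$ be the union of the $A_{n,\mu}$ with $cn-\mu\leq l$. The natural $E_\infty$-operad action \cite{BergerFresse,McClureSmith} is by operations of nonpositive degree, so $A$ is an equivariant level-filtered algebra. We have $A(l)\simeq S^*(X;\F)$ for $l\geq cD$.

The cohomology of $\gr A$ is the exterior algebra $\Lambda Q$, with $Q^{m_j}$ in level
\[l_j=cm_j-1.\]
No $l_j$ is a sum of two or more such levels, since reduction modulo $c$ shows that more than $c$ summands would be needed. In a level $cn-\mu\leq cD$, all tensor powers of $\gr A$ lie in the single degree $n$. Their mapping spaces to $\gr A$ are therefore discrete, and $\gr A\simeq\Lambda Q$ as equivariant algebras.

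The homotopy fixed points $T(l)=A(l)^{hE}$ form a level-filtered algebra over $C^*(E)=\F^{hE}$, with
\[\gr T\simeq C^*(E)\otimes\Lambda Q,\qquad H^*(T(cD))=H^*_E(X;\F).\]
We write $T_Z=T\otimes\OO_Z$.

\section{Weights}\label{sec:weights}
We first filter the cochains of $E$ in a way that depends on a point of $\Aff^s=\operatorname{Spec}R$, where $R=\F[\lambda_1,\dots,\lambda_s]$.

\begin{Def}
Let $a_0,\dots,a_s$ be the coordinates on $E_0\times G_0$. In the ring $R^E$ of functions, put $y_0=a_0$ and $y_i=a_i-\lambda_ia_0$ for $i\geq1$. The monomials $y^\alpha$ with all exponents less than $p$ form a basis, and we give $y^\alpha$ the weight $p\alpha_0+\alpha_1+\dots+\alpha_s$. Let $B$ be the cochain complex $B^q=(R^E)^{\otimes q}$ of $E$, filtered by total weight.
\end{Def}

For an additive function $y$ on $E$, let $\gamma(y)$ be the $2$-cocycle $(g,h)\mapsto\gamma_p(y(g),y(h))$, where $\gamma_p(x,x')=((x+x')^p-x^p-x'^p)/p$. The classes $t_i=[\gamma(a_i)]$, $i\geq1$, are the usual polynomial generators of $H^*(G_0;\F)$.

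\begin{Prop}\label{prop:B}
The filtered complex $B$ has the following properties:
\begin{enumerate}
\item It is a weight-filtered algebra with $|B|\simeq C^*(E)\otimes R$.
\item Put $b_i=[y_i]$ and $v_i=[\gamma(y_i)]$. Both $|B|$ and $\gr^WB$ have cohomology $\Lambda(b_0,\dots,b_s)\otimes R[v_0,\dots,v_s]$, and $H^*(B_w)$ is the span of the monomials of weight $\leq w$. The weights of $b_0,v_0$ are $p,p^2$, and those of $b_i,v_i$ are $1,p$ for $i\geq1$.
\item We have $t_i=v_i+\lambda_i^pv_0$.
\end{enumerate}
\end{Prop}
\begin{proof}\leavevmode
\begin{enumerate}
\item The relations $y_0^p=y_0$ and $y_i^p=y_i+(\lambda_i-\lambda_i^p)y_0$ do not raise weight. The $y_i$ are primitive, so the coproduct is homogeneous. Hence $B$ is the totalization of a cosimplicial filtered commutative ring.
\item The differential and the cup product depend only on the coaugmented coalgebra $R^E$, so they are homogeneous. The coalgebra automorphism $a^\alpha\mapsto y^\alpha$ carries the standard generators of $H^*(E;R)$ to the $b_i$ and $v_i$.
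\item We have $\gamma(\lambda y)=\lambda^p\gamma(y)$, and $\gamma(y+y')-\gamma(y)-\gamma(y')$ is, up to sign, the coboundary of $\gamma_p(y,y')$.\qedhere
\end{enumerate}
\end{proof}

Put $\varepsilon=2(p+2)/p^2$. As $p\geq5$ and $3d-1\leq p-2$, we have
\begin{equation}\label{eq:eps}\tag{$\star$}
(p-1)\varepsilon>2,\qquad 3(1-d\varepsilon)>1-\varepsilon>0.
\end{equation}

\begin{Def}
A class of degree $i$ and weight $w$ has \emph{reduced degree} $\delta=i-2w/p^2$. It is \emph{low} if $i$ is even and $\delta<0$, or if $i$ is odd and $\delta<1-\varepsilon$. This amounts to $i<\theta(w)$ for a nondecreasing integer-valued function $\theta$. A weight-graded complex is \emph{high} if it has no nonzero low cohomology classes.

A \emph{base} is an integral scheme $Z$, projective over $\Aff^s$, whose image contains the origin. Let $B_Z$ be the pullback of $B$. For a weight-filtered object $N$ of $\DD(Z)$ and a point $z\in Z$, let $N^z$ be the derived fibre of $\gr^WN$, with $\Gamma$ forgotten. We call $N$ \emph{high} if each $\gr^W_wN$ is perfect and each $N^z$ is high. In that case $|N|/N_w$ lies in degrees $\geq\theta(w)$.
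\end{Def}

The weight that a generator of $H^*(X)$ needs will jump as $z$ varies. We accommodate this by replacing $Q$ with complexes of length one.

\begin{Def}
Put $w_j=p^2(m_j-1)/2+(p+2)$ and $w_j'=w_j+(j-1)(p+2)$. A \emph{generating complex of type $j$} is a weight-filtered complex $V_j$ of vector bundles on $Z$ with $\Gamma$-action, with terms in degrees $m_j$ and $m_j+1$, placed in level $l_j$. We require each term to be a finite sum of objects $Y\langle w\rangle$ with $w_j\leq w\leq w_j'$, and the differential of $|V_j|$ to be surjective with kernel $Q^{m_j}\otimes\OO_Z$.
\end{Def}

\begin{Ex}\label{ex:monomials}
Let $x$ and $x'$ be homogeneous elements of $V_j^z$ of odd and even degree respectively, and let $i\geq 1$. Then
\begin{gather*}
\delta(v_0)=0,\quad \delta(b_0)=1-2/p,\quad \delta(b_i)=1-2/p^2,\quad \delta(v_i)=2-2/p,\\
1-j\varepsilon\leq\delta(x)\leq1-\varepsilon,\qquad 2-j\varepsilon\leq\delta(x')\leq2-\varepsilon.
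\end{gather*}
By \eqref{eq:eps}, monomials in such elements satisfy the following.
\begin{enumerate}
\item[(a)] Every monomial other than a power of $v_0$ has $\delta>0$.
\item[(b)] A low monomial has the form $v_0^ex$, with $x$ an odd element of some $V_j^z$ of weight $>w_j$.
\item[(c)] An even monomial in $H^*(B^z)$ other than a power of $v_0$ has $\delta>2-\varepsilon$.
\end{enumerate}
For (b), note that a low monomial is odd by (a). Three odd factors already give $\delta>1-\varepsilon$, and so does one factor $b_i$ or one even factor other than $v_0$.
\end{Ex}

\section{Cells}\label{sec:cells}
A free strict algebra is not free in the $E_\infty$ sense. In this section we show that its additional cells are attached along low classes.

\begin{Def}
Let $M$ be a level-graded or level-filtered algebra. To \emph{attach a cell} $K$ along $K[-1]\to M(l)$ is to form the pushout of $\mathbf 1\leftarrow\Sym(K[-1])\to M$, with $K$ placed in level $l$.

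Let $L$ be level-graded with $L(0)=\mathbf 1$. Put $\sk_0L=\mathbf1$. Given $\sk_{l-1}L\to L$, let $K_l$ be its cofibre in level $l$, and form $\sk_lL$ by attaching $K_l$ along the canonical map $\chi_l\colon K_l[-1]\to(\sk_{l-1}L)(l)$. The canonical null-homotopy in $L$ gives a map $\sk_lL\to L$, which is an equivalence in levels $\leq l$.
\end{Def}

This construction commutes with symmetric monoidal functors that preserve colimits. Let $\TAQ$ be the functor of derived indecomposables of augmented algebras \cite{BasterraMandell}. It preserves colimits and sends $\Sym U$ to $U$, so $K_l\simeq\TAQ(L)(l)$.

\begin{Prop}\label{prop:cells}
Let $L$ be the free strict algebra on generating complexes $V_1,\dots,V_j$, and put $V_i=0$ for $i>j$.
\begin{enumerate}
\item The inclusion $\Lambda(Q^{m_1}\oplus\dots\oplus Q^{m_j})\otimes\OO_Z\to|L|$ is an equivalence.
\item If $l=l_i$ for some $i$, then $(\sk_{l-1}L)(l)=0$ and $K_l=V_i$.
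\item For all other $l$, the complex $\gr^W_wK_l[-1]$ lies in degrees $<\theta(w)$, and it is zero for large $w$.
\end{enumerate}
\end{Prop}
\begin{proof}\leavevmode
\begin{enumerate}
\item Locally, $|L|$ is the tensor product of this exterior algebra with Koszul complexes $\Lambda(x)\otimes\F[dx]$. These are quasi-isomorphic to $\F$.
\item No $l_i$ is a sum of two or more of the $l_h$.
\item The claim is local on $Z$ and we may forget $\Gamma$. Filter $\gr^WL$ by the number of odd factors. The associated graded has zero differential, and $\TAQ$ takes tensor products to sums. So it suffices to treat $P=\Lambda(x)$ with $|x|=m$ and $P=\F[x']$ with $|x'|=m+1$, where $m=m_i$ and the generator has weight at least $w_i$. Grade $P$ by word length $\mu$.

The free algebra on the generator maps to $P$ by an equivalence in lengths $\mu<p$, where $|\Sigma_\mu|$ is invertible. So all further cells have $\mu\geq p$.

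The bar construction is the suspension of augmented algebras, and hence shifts $\TAQ$ by $[1]$. Apply it once to $\Lambda(x)$ or twice to $\F[x']$. The cohomology of the result $P'$ is $\operatorname{Tor}$ over an exterior algebra on a class of degree $m$, so in length $\mu$ it lies in degree $\mu(m-1)$. The condition of lying in degrees $\leq\mu(m-1)$ in each length $\mu$ is preserved by tensor products and colimits. Since $\TAQ(P')$ is the realization of the iterates of $\Sym^{>0}$ on the augmentation ideal, it satisfies this condition too.

Thus $\TAQ(P)[-1]$ lies, in length $\mu$, in degrees at most the odd number $\mu(m-1)+3$, and its weight is at least $\mu w_i$. For $\mu\geq p$, a class of that degree has $\delta\leq3-p\varepsilon<1-\varepsilon$ by \eqref{eq:eps}, so it is low.\qedhere
\end{enumerate}
\end{proof}

\section{Filtering the Borel construction}
We now lift the weights to $T$, at the cost of one equation on $\Aff^s$ for each basis element of the coinvariants $Q_\Gamma$.

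\begin{Prop}\label{prop:main}
There is a nonempty closed subset of $\Aff^s$, of dimension at least $s-\dim Q_\Gamma$, on which $f(\lambda)$ vanishes for every homogeneous $f\in\F[t_1,\dots,t_s]$ that maps to zero in $H^*_{G_0}(X;\F)$.
\end{Prop}

The proof is an induction on the level, for which we need a definition and two lemmas. An \emph{$l$-model} over a base $Z$ consists of:
\begin{itemize}
\item generating complexes $V_j$ for all $j$ with $l_j\leq l$, whose free strict algebra we call $L$;
\item a level-filtered $B_Z$-algebra $M$ of weight-filtered objects, obtained from $B_Z$ by attaching the cells $K_1,\dots,K_l$ of $L$ along lifts of the maps $\chi_i$, so that $\gr M\simeq B_Z\otimes\sk_lL$;
\item a map $\varphi\colon|M|\to T_Z$ of level-filtered $|B_Z|$-algebras, with a homotopy from $\gr\varphi$ to the map induced by $|\sk_lL|\to|L|\to\Lambda Q\otimes\OO_Z$.
\end{itemize}
We require $M(i)$ to be high for all $i\leq l$. The map $\varphi$ is an equivalence in levels $\leq l$. Models pull back along maps of bases, and $B$ is a $0$-model over $\Aff^s$.

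\begin{Lem}\label{lem:extend}
If $l$ is not one of the $l_j$, every $(l-1)$-model extends to an $l$-model over the same base.
\end{Lem}
\begin{proof}
Put $K=K_l[-1]$ and $N=M(l-1)$. As $\varphi$ is an equivalence in level $l-1$, the following square is cartesian.
\[\xymatrix{
|M(l)|\ar[r]^{\varphi}\ar[d] & T_Z(l)\ar[d]\\
|B_Z|\otimes|\sk_{l-1}L|(l)\ar[r] & |B_Z|\otimes|L|(l)
}\]
So $|\chi_l|$ and its canonical null-homotopy lift to a map $\alpha\colon|K|\to|M(l)|$ and a null-homotopy of $\varphi\alpha$. We need a weight-filtered map $K\to M(l)$ that compatibly lifts both $\alpha$ and $\chi_l$.

Let $\Delta(K,N)$ be the cofibre of the map of mapping complexes $\hom(K,N)\to\hom(|K|,|N|)$. It is exact in both variables. Since $N$ is the fibre of $M(l)\to(\gr M)(l)$, the obstruction lies in $H^0\Delta(K,N)$. The object $K$ is a finite extension of the objects $(\gr^W_wK)\langle w\rangle$, and
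\[\Delta\bigl((\gr^W_wK)\langle w\rangle,N\bigr)\simeq\hom(\gr^W_wK,\,|N|/N_w).\]
The source lies in degrees $<\theta(w)$ by Proposition~\ref{prop:cells}, and the target lies in degrees $\geq\theta(w)$. Hence the obstruction group is zero.

Attach $K_l$ along the lift and extend $\varphi$ by the null-homotopy. The new level $l$ is an extension of $B_Z\otimes L(l)$ by $N$. Monomials in $L(l)$ have at least two factors, so this extension is high by Example~\ref{ex:monomials}(b).
\end{proof}

The next lemma is the reason that the weights grow only linearly with $j$. It imitates the fact that a graded Lie algebra which is generated in weight one and vanishes above weight $n$ has its relations in weights at most $n+1$.

\begin{Lem}\label{lem:even}
Let $M$ be an $(l_j-1)$-model and $N=M(l_j-1)$. For every $z\in Z$, the nonzero even-degree classes in $H^*(N^z/B^z)$ have $\delta\geq2-j\varepsilon$.
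\end{Lem}
\begin{proof}
We omit the superscript $z$, so that all objects are weight-graded complexes over a field, and we consider only levels below $l_j$. As in Proposition~\ref{prop:cells}(1), $H^*(\gr M)$ is the free graded-commutative $H^*(B)$-algebra on $U=\bigoplus_{h<j}H^*(V_h)$.

The quotient $M/B$ is high in each level. Indeed, by Example~\ref{ex:monomials}(a) a low class in it is odd with $0<\delta<1-\varepsilon$. Its boundary in $H^*(B)$ vanishes by Example~\ref{ex:monomials}(c), so it comes from $M$, which is high.

The cotangent complex $\LL$ of $M$ over $B$ is built by successively attaching the free modules $M\otimes K_i$. Its $i$-th stage $\LL_i$ agrees with $\LL$ in levels $\leq i$. Starting from $\Omega_0=0$, we construct maps of $M$-modules $\LL_i\to\Omega_i$, where $\Omega_i$ is built only from the modules $M\otimes V_h$ with $l_h\leq i$, and the map is the identity on these cells.

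Suppose $\Omega_i$ is given. Since $l_h$ is not a sum of smaller such levels, $\gr\Omega_i$ is free on the $V_h$. In levels $\leq i$ the universal derivation gives a map $M/B\to\Omega_i$, and on $H^*\gr$ this is the de Rham differential in the variables $U$. Its kernel consists of multiples of $p$-th powers of even elements of $U$, which have $\delta>2$. Its cokernel has no low classes: by Example~\ref{ex:monomials}(b) these would be spanned by elements $v_0^e\,dx=d(v_0^ex)$. So the cofibre $C_i$ of $M/B\to\Omega_i$ is high in levels $\leq i$, and the same follows for $\Omega_i$.

If $i+1$ is one of the $l_h$, let $\Omega_{i+1}$ be the pushout of $\LL_{i+1}\leftarrow\LL_i\to\Omega_i$. Otherwise $\gr\Omega_i$ has no low classes in level $i+1$, again by Example~\ref{ex:monomials}(b), so $\Omega_i(i+1)$ is high. The attaching map $K_{i+1}[-1]\to\Omega_i(i+1)$ is then null by Proposition~\ref{prop:cells}(3), and our map extends to $\LL_{i+1}\to\Omega_{i+1}=\Omega_i$.

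Now take $i=l_j-1$ and consider even classes with $\delta<2-j\varepsilon$. As $C_i(i)$ is high, such classes in $H^*(N/B)$ inject into $H^*(\Omega_i(i))$. The complex $\Omega_i(i)$ is an iterated extension of the complexes $M(i-l_h)\otimes V_h$ with $h<j$, and each $M(i-l_h)$ is high. A tensor product of two odd classes therefore has
\[\delta\geq(1-\varepsilon)+(1-(j-1)\varepsilon)=2-j\varepsilon,\]
and a tensor product of two even classes has $\delta\geq2-(j-1)\varepsilon$. So $\Omega_i(i)$ has no classes of the kind considered.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We construct, for each $l$, an $l$-model over a base whose image in $\Aff^s$ has codimension at most $\sum_{l_j\leq l}\dim Q^{m_j}_\Gamma$. By Lemma~\ref{lem:extend}, it is enough to pass from an $(l-1)$-model $M$ to an $l$-model when $l=l_j$. Write $m=m_j$, $e=(m+1)/2$, $w'=w_j'$, $Q_Z=Q^m\otimes\OO_Z$ and $N=M(l-1)$. The connecting map of the level filtration of $T$ gives
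\[\alpha\colon Q_Z[-m-1]\to T_Z(l-1)\simeq|N|.\]

\emph{The equations.} A class of degree $i$ and weight $>w'$ has $\delta<i-m+1-j\varepsilon$. There are no such classes in $N^z/B^z$ with $i\leq m+1$. For $i=m+1$ this is Lemma~\ref{lem:even}. For $i\leq m$ it holds because all monomials occurring in $N^z$ have $\delta\geq0$, and the odd ones have $\delta>1-j\varepsilon$. In $H^*(B^z)$, the only such monomial is $v_0^e$, by Example~\ref{ex:monomials}. Hence $|N|/N_{w'}$ lies in degrees $\geq m+1$, and
\[H^{m+1}(|N|/N_{w'})=\OO_Z\cdot v_0^e.\]
The obstruction to lifting $\alpha$ to $N_{w'}$ is therefore a linear map
\[F\colon Q^m_\Gamma\to H^0(Z,\OO_Z),\]
which is compatible with change of base.

We claim that $F$ vanishes at every point $z$ over the origin. Pull everything back to the residue field of $z$. There $y_i=a_i$, so restriction of cochains from $E$ to $E_0$ preserves weights. Extend scalars along this restriction, and let $N'$ be the resulting module. The estimates for $i\leq m$ still apply, so $v_0^e$ is nonzero in $H^{m+1}(|N'|/N'_{w'})$. On the other hand, $T$ has become $C^*(E_0)\otimes A$, whose connecting maps vanish. Thus $F(z)=0$.

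The ring $R'=H^0(Z,\OO_Z)$ is a domain, finite over $R$, and $Z$ surjects onto its spectrum. By the claim and Krull's height theorem, the zero locus of $F$ in $\operatorname{Spec}R'$ has a component of codimension at most $\dim Q^m_\Gamma$ that meets the fibre over the origin. Replace $Z$ by an integral closed subscheme surjecting onto this component. We can now lift $\alpha$ to $N_{w'}$.

\emph{The generators.} For $w_j\leq w\leq w'$, put $P_w=N_{w'}/N_w$. Since $N$ is high, $P_w$ is perfect and its fibres lie in degrees $\geq m+1$. Represent it by a complex of vector bundles starting in degree $m+1$. Over a dense open set, the image of $\alpha\colon Q_Z\to P_w^{m+1}$ is a subbundle. Replace $Z$ by the closure of the resulting section of the Grassmann bundle, for each $w$ in turn. This does not change the image of $Z$ in $\Aff^s$.

Now the saturation $Y_w$ of the image of $Q_Z$ in $H^{m+1}(P_w)$ is a vector bundle, and each of its fibres injects into $H^{m+1}$ of the fibre of $P_w$. As saturations, the $Y_w$ are preserved by $\Gamma$ and form a sequence
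\[Q_Z=Y_{w_j-1}\to Y_{w_j}\to\dots\to Y_{w'}=0,\]
where the first equality is a definition. Let $V_j$ be the complex
\[\bigoplus_{w=w_j}^{w'}Y_{w-1}\langle w\rangle\longrightarrow\bigoplus_{w=w_j}^{w'}Y_w\langle w\rangle\]
in degrees $m$ and $m+1$. The differential sends $y\in Y_{w-1}\langle w\rangle$ to its image in $Y_w\langle w\rangle$ minus its copy in $Y_{w-1}\langle w-1\rangle$, the second term being omitted for $w=w_j$. This is a generating complex of type $j$, and $(V_j)_w\simeq\fib(Q_Z\to Y_w)[-m]$ for $w_j\leq w\leq w'$. The squares
\[\xymatrix{
Q_Z[-m-1]\ar[r]^-{\alpha}\ar[d] & N_{w'}\ar[d]\\
Y_w[-m-1]\ar[r] & P_w
}\]
are coherently natural in $w$, because they factor through the truncations $\tau^{\leq m+1}P_w$, which are shifted sheaves. Taking vertical fibres gives a weight-filtered map $\partial\colon V_j[-1]\to N$ with $|\partial|\simeq\alpha$. Attach $V_j$ along $\partial$, and extend $\varphi$ by the canonical null-homotopy of $\alpha$ in $T_Z(l)$. By Proposition~\ref{prop:cells}(2), this gives the data of an $l$-model.

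\emph{The new level is high.} It is the cofibre of $B_Z\otimes V_j[-1]\to N$. By Example~\ref{ex:monomials}(b), we must show that $v_0^i\,\partial x\neq0$ for all $i\geq0$ and all nonzero $x\in H^m(V_j^z)$ of weight $w>w_j$. Such an $x$ is an element of the fibre of $Y_{w-1}$ that dies in the fibre of $Y_w$. The image of $\partial x$ in the cohomology of the fibre of $P_{w-1}$ is $\pm x$, so $\partial x\neq0$.

If $v_0^i\,\partial x$ were nonzero and killed by $v_0$, it would be the boundary of a class in the cofibre of $v_0$ on $N^z$. That class would have degree $m+2i+2$ and the same $\delta$ as $x$, so it would be low. But the cofibre is built from monomials without $v_0$. The low ones among these are single elements of $V_h^z$ with $h<j$, and have degree less than $m$. This completes the induction.

\emph{Conclusion.} Take a $cD$-model and put $N=M(cD)$, so that $|N|\simeq T_Z(cD)$. Let $f$ have degree $2n$ and map to zero in $H^*_{G_0}(X;\F)$, hence in $H^*(|N|)$. Put $w=p^2n-1$. By Example~\ref{ex:monomials}(a), the map
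\[\OO_Z\cdot v_0^n=H^{2n}(|B_Z|/(B_Z)_w)\to H^{2n}(|N|/N_w)\]
is injective. By Proposition~\ref{prop:B}(3), the class of $f$ on the left is $f(\lambda)^pv_0^n$. So $f(\lambda)$ vanishes on the image of $Z$.
\end{proof}

\begin{proof}[Proof of Main Theorem]
The indecomposables of $H^*(X;\Z)$ form a lattice $\widetilde Q$ of rank $k$ with $\widetilde Q/p=Q$. Let $G_0$ be the kernel of the action on $\widetilde Q$, let $s$ be its rank, and choose a complement $\Gamma$. The assumptions of Section~\ref{sec:borel} hold.

Filter $\widetilde Q$ by pure $\Gamma$-sublattices with rationally irreducible quotients, and let $q$ of these quotients be nontrivial. On each of them $\Gamma$ acts through a group of order $p$, so faithfulness gives $r-s\leq q$. Each is a module of rank one over $\Z[\zeta_p]$, so it has rank $p-1$ over $\Z$ and one-dimensional coinvariants modulo $p$. As coinvariants are right exact,
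\[\dim Q_\Gamma\leq k-q(p-2)\leq k-(r-s).\]
The closed set in Proposition~\ref{prop:main} therefore has dimension at least $r-k$.

Let $J\subset\F[t_1,\dots,t_s]$ be the ideal of classes restricting to zero on every isotropy group of $G_0$. The dimension of its zero set is the largest rank of such a group. Since $X$ is finite-dimensional, the homogeneous elements of $J$ are nilpotent in $H^*_{G_0}(X;\F)$, as the skeletal filtration shows; see \cite{Quillen}. So the zero set of $J$ contains the closed set of Proposition~\ref{prop:main}, and some isotropy group has rank at least $r-k$.
\end{proof}

\end{document}
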